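\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\del{\partial}
\newcommand{\Aut}{\textup{Aut}}
\newcommand{\Diff}{\textup{Diff}}
\newcommand{\Cont}{\textup{Cont}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Contact spheres with infinitely generated mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sphere of dimension $2n{-}1\geq 7$ carries a homotopically standard, Stein fillable contact structure whose contact mapping class group is not finitely generated. Thus Sullivan's finiteness theorem for simply connected manifolds fails in the contact category. The obstruction comes from torsion in positive symplectic homology, on which symplectomorphisms of the filling act through their boundary values. In dimensions at least $9$ we also find contact spheres whose mapping class group contains every finitely presented group.
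\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Sullivan \cite{Sul}, the mapping class group of a closed simply connected manifold of dimension at least $6$ agrees with an arithmetic group up to finite index and finite kernels. In particular it is finitely presented. Smith \cite[\S 2]{Smith} has put forward such finiteness properties as a guide to symplectic mapping class groups, and there finite generation can fail, as work of Sheridan--Smith \cite{SS} and Smirnov \cite{Smi} on $K3$ surfaces shows.

Much less is known about the contact mapping class group $\pi_0\Cont(M,\xi)$ in high dimensions. Non-trivial elements, or non-trivial loops of contact structures, have been found by Bourgeois \cite{Bou}, Massot--Niederkr\"uger \cite{MN} and Gironella \cite{Gir}, and on spheres by Bowden--Crowley \cite{BC}. These results leave the most basic part of the comparison with Sullivan's theorem open:

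\begin{question}\label{q:main}
Is the contact mapping class group of a closed simply connected contact manifold finitely generated? Is this at least true for Stein fillable contact spheres?
\end{question}

Every countable group embeds in a finitely generated one, so no supply of subgroups can settle this. As Smith stresses in the symplectic setting, one needs an action of the whole group. We use such an action to give a negative answer in every odd dimension from $7$ on.

\begin{theorem}[Failure of Finite Generation]\label{thm:main}
Let $(M,\xi_0)$ be a closed, simply connected, Stein fillable contact manifold of dimension $2n{-}1\ge 7$ with $c_1(\xi_0)=0$; e.g.\ the standard sphere. Then $\xi_0$ is homotopic, as an almost contact structure, to a Stein fillable contact structure $\xi$ such that $\pi_0\Cont(M,\xi)$ is not finitely generated.
\end{theorem}

\noindent To our knowledge these are the first simply connected examples. The same method shows that there is no restriction on the finitely presented subgroups either.

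\begin{theorem}[Arbitrary Subgroups]\label{thm:universal}
Let $(M,\xi_0)$ be as above, with $2n{-}1\geq 9$. Then $\xi_0$ is homotopic, as an almost contact structure, to a Stein fillable contact structure $\xi'$ such that every finitely presented group embeds in $\pi_0\Cont(M,\xi')$, as a group of formally trivial mapping classes.
\end{theorem}

\noindent Here \emph{formally trivial} means isotopic to the identity through formal contactomorphisms, as in \cite{Gir}. Gironella asked there for formally trivial classes of infinite order, and Fern\'andez--Mu\~noz-Ech\'aniz \cite{FM} found the first ones, in dimension $3$.

Our starting point is an idea of Bowden--Crowley \cite{BC}. They observed that if a Liouville domain $W$ has asymptotically dynamically convex (ADC) boundary in the sense of Lazarev \cite{Laz}, then compactly supported symplectomorphisms act trivially on the positive symplectic homology $SH^+_*(W)$. When $W$ is flexible this group is the cohomology of $W$. By extending a monodromy over additional flexible handles they obtained obstructions to open books, and by applying the $h$-principle to diffeomorphisms of $W$ they obtained loops of contact structures. We need their observation in the following functorial form.

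\begin{theorem}\label{thm:action}
Let $W$ be a Liouville domain with $c_1(W)=0$ whose boundary $(Y,\xi)$ is simply connected and ADC. Then there is a homomorphism
\[\rho\colon\pi_0\Cont(Y,\xi)\to\Aut\big(SH^+_*(W;\Z),\Delta\big)\]
to the group of graded automorphisms commuting with the BV operator, such that $\rho(\del\Phi)=\Phi_*$ for every Liouville automorphism $\Phi$ of the completion of $W$.
\end{theorem}

\noindent That $SH^+_*$ is independent of the filling is due to Cieliebak--Oancea \cite[\S 9.5]{CO} and Lazarev \cite{Laz}, and for $\Delta$ this is due to Zhou \cite{Zhou}. We use their neck stretching argument, arranged so that the identification is canonical.

For flexible $W$ the group $SH_*^+(W)$ is finitely generated, which is too small for our purposes. We therefore work with domains that are flexible outside a cotangent bundle $T^*Q$. Exotic contact spheres have been built from cotangent bundles before, by Seidel \cite{Sei}, Lazarev \cite{Laz} and Alves--Meiwes \cite{AM} among others. What is new here is that diffeomorphisms of $Q$ survive the construction, and that their action cannot be contained in any finitely generated group. The argument also shows that the fundamental group of the space of contact structures on a sphere need not be finitely generated (cf.\ Theorem \ref{thm:loops}).

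\subsection*{Outline of the proof of Theorem \ref{thm:main}:}
We construct a finitely presented perfect group $\Gamma$, a class $x\in H_3(\Gamma)$ and automorphisms $\phi_k$ of $\Gamma$ such that
\[\phi_{k*}x-x\ \text{ has order }\ 2^k.\]
All the $\phi_k$ are realised by diffeomorphisms of one closed $n$-manifold $Q$. We attach flexible handles to $D^*Q$ to get a domain $W$ with boundary $M$. The $h$-principle extends the cotangent lifts over $W$, which gives contactomorphisms $\psi_k$ of $M$.

The group $SH^+_*(W)$ is closely related to the homology of the free loop space $LQ$ and has infinite rank. However, passing to homology with respect to $\Delta$ turns the contribution of the non-contractible loops into torsion, while $H_3(\Gamma)$ survives in degree one. So $\pi_0\Cont(M,\xi)$ acts on an abelian group which is finitely generated modulo torsion. A finitely generated group of automorphisms can only change a given class by torsion of bounded order, so it cannot contain all the $\psi_k$.

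\subsection*{Conventions}
Coefficients are integral unless others are shown. Contact structures are cooriented and contactomorphisms preserve the coorientation. We call an abelian group \emph{tame} if its quotient by the torsion subgroup is finitely generated. Tameness passes to subgroups, quotients and finite sums, and a group is tame if it has a tame subgroup with finitely generated quotient.

\section{Background}

\subsection{Weinstein Cobordisms and Flexibility}
A Weinstein cobordism is \emph{flexible} if its critical handles are attached along loose Legendrian links \cite{Mur}.

\begin{theorem}[Cieliebak--Eliashberg {\cite[Chapters 13, 14]{CE}}]\label{thm:CE}
Let $C$ be a cobordism of dimension $2n\geq6$ with a Morse function whose indices are at most $n$, and a non-degenerate $2$-form $\eta$ which underlies a Weinstein structure near $\del_-C$. Then this structure extends to a flexible Weinstein structure with the given Morse function, whose symplectic form is homotopic to $\eta$. Two flexible extensions whose symplectic forms are homotopic are Weinstein homotopic. Here homotopies of forms are through non-degenerate forms, and all homotopies are fixed near $\del_-C$.
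\end{theorem}

A \emph{Liouville automorphism} of a Liouville domain $(W,\lambda)$ is a diffeomorphism $\Phi$ of the completion $\widehat W$ such that $\Phi^*\lambda-\lambda$ is the differential of a compactly supported function. Near infinity it is the lift of a contactomorphism $\del\Phi$ of $\del W$. An example is the cotangent lift $T^*f$ of a diffeomorphism $f$ of a closed manifold $Q$.

We say that $W$ is \emph{flexible relative to $Q$} if it is obtained from $D^*Q$, with its canonical Liouville form, by attaching a flexible Weinstein cobordism. Then $\del W$ is Stein fillable \cite[Chapter 13]{CE}. The following is a relative version of the construction in \cite[\S 4]{BC}.

\begin{corollary}\label{cor:hprinciple}
Let $W$ be flexible relative to $Q$ and let $F$ be a diffeomorphism of $W$ equal to $T^*f$ near $Q$. Suppose that $F^*d\lambda$ is homotopic to $d\lambda$ through non-degenerate forms, relative to a neighbourhood of $Q$. Then there is a Liouville automorphism $\Phi$, equal to $T^*f$ near $Q$, such that $\del\Phi$ is smoothly isotopic to $F|_{\del W}$.
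\end{corollary}

\begin{proof}
The forms $\lambda$ and $F^*\lambda$ agree near a thin disc bundle $D^*_\epsilon Q$. Both make its complement a flexible Weinstein cobordism, since $F(D^*_\epsilon Q)$ is a thin disc bundle for another metric. By Theorem \ref{thm:CE} they are joined by a Liouville homotopy $\lambda_t$ which is constant on $D^*_\epsilon Q$. Moser's argument \cite[Proposition 11.8]{CE} gives an isotopy $h_t$ of the completion, fixed near $Q$, such that $h_t^*\lambda_t-\lambda$ is the differential of a compactly supported function. Take $\Phi=\widehat F\circ h_1$, where $\widehat F$ is the completion of $F$.
\end{proof}

\subsection{Symplectic Homology}
We refer to \cite{Sei,CO,Ab} for the definitions. For a Liouville domain $W^{2n}$ with trivialised canonical bundle there is an exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^{n-k}(W)\to SH_k(W)\xrightarrow{\ j_k\ }SH^+_k(W)\to H^{n-k+1}(W)\to\cdots
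\end{equation}
Both $SH_*$ and $SH_*^+$ carry a BV operator $\Delta$ of degree one with $\Delta^2=0$, and $j$ commutes with $\Delta$. Liouville automorphisms act on all of this. On the homology of a free loop space $LQ$ we set $\Delta x=a_*([S^1]\times x)$, where $a\colon S^1\times LQ\to LQ$ rotates loops.

\begin{theorem}[\cite{Vit,Ab,Cie,BEE}]\label{thm:SH}
Let $Q$ be a closed spin manifold with $H_1(Q)=0$. Let $W$ be simply connected and flexible relative to $Q$, with $c_1(W)=0$. Then there is a homomorphism $\pi\colon SH_*(W)\to H_*(LQ)$ with the following properties.
\begin{enumerate}
\item It intertwines the operators $\Delta$, and $\pi\otimes\Q$ is an isomorphism.
\item The composite $H^{n-k}(W)\to H_k(LQ)$ is restriction to $H^{n-k}(Q)\cong H_k(Q)$ followed by the inclusion of the constant loops.
\item If a Liouville automorphism $\Phi$ equals $T^*f$ near $Q$, and $f$ preserves the orientation, then $\pi\circ\Phi_*=(Lf)_*\circ\pi$.
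\end{enumerate}
\end{theorem}

\noindent The map $\pi$ is Viterbo's transfer map $SH_*(W)\to SH_*(D^*Q)$ followed by the isomorphism $SH_*(D^*Q)\cong H_*(LQ)$. For spin manifolds the latter holds over $\Z$ and respects $\Delta$ by \cite{Ab}. The transfer map is a rational isomorphism for subcritical handles by \cite{Cie}, and for flexible handles by the surgery triangle of \cite{BEE} and the vanishing of Legendrian homology for loose links. Property (3) is the naturality of these two maps: $\Phi$ carries the moduli spaces defining them to those for another choice of auxiliary data, and $f$ preserves the spin structure because it is unique.

The \emph{degree} of a non-degenerate Reeb orbit in $(Y^{2n-1},\xi)$ is $|\gamma|=\mu_{CZ}(\gamma)+n-3$. One calls $(Y,\xi)$ \emph{ADC} if there are contact forms $\alpha_1\geq\alpha_2\geq\cdots$ and numbers $D_i\to\infty$ such that the contractible orbits of $\alpha_i$ of period less than $D_i$ are non-degenerate and of positive degree. After rescaling the $\alpha_i$, this gives for any $D$ and any contact form $\alpha$ a form $\beta<\alpha$ with this property up to period $D$.

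\begin{theorem}[Lazarev \cite{Laz}]\label{thm:ADC}
If $W$ is as in Theorem \ref{thm:SH} and $n\geq4$, then $\del W$ is ADC.
\end{theorem}

\noindent We indicate how this is contained in the surgery theorems \cite[Theorems 3.15, 3.17, 3.18]{Laz}. By handle trading and Theorem \ref{thm:CE} we may assume that the handles attached to $D^*Q$ have indices $2,\dots,n$, in increasing order. For a bumpy metric the Conley--Zehnder indices on $\del D^*Q$ are Morse indices of geodesics. So every orbit, contractible or not, has degree at least $n-3>0$. The ADC condition for \emph{all} orbits is preserved by $2$-handles over which the trivialisation of the canonical bundle extends; see also \cite[\S 3.3]{Zhao} for this formulation. The remaining subcritical and flexible handles preserve the ADC condition.

\subsection{The Action of Contactomorphisms}
Let $(Y,\xi)$ be as in Theorem \ref{thm:action}. In this subsection a \emph{filling} is any Liouville domain $W$ with $c_1(W)=0$, together with an identification of its contact boundary with $(Y,\xi)$. The Liouville flow embeds the symplectisation $SY$ in $\widehat W$. A contact form $\alpha$ defines a coordinate $r_\alpha$ on $SY$ by $\lambda=r_\alpha\alpha$, and we call the sets $\{r_\alpha\geq1\}$ \emph{upper sets}.

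\medskip
\noindent\textbf{Floer data:}
A Hamiltonian $H\geq 0$ on $SY$ is \emph{admissible} if, for some non-degenerate $\alpha$, it is obtained as follows. Take a convex function of $r_\alpha$ which vanishes exactly for $r_\alpha\leq1$ and is linear at infinity, with slope not a period, and make the usual small time-dependent perturbation near the non-constant orbits. We extend $H$ by zero to $\widehat W$, as in \cite[\S 2]{Zhou}. The non-constant orbits have positive action $\mathcal A(x)=\int x^*\lambda-\int H\,dt$, and their orientation lines generate the complex $CF^+(H,J)$, with homology $HF^+(H,J)$. Gradings and orientation lines are defined using discs in $SY$, so they do not depend on the filling.

Write $H\prec H'$ if $\max_tH_t\leq\min_tH'_t$ and $H'$ is so much steeper than $H$ that the maximum principle applies to a homotopy between them, cf.\ \cite[\S 3e]{Sei}. We use three kinds of Floer data:
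\begin{enumerate}
\item[(a)] pairs $(H,J)$, which define the differential;
\item[(b)] monotone homotopies from $(H,J)$ to $(H',J')$, which define continuation maps;
\item[(c)] families of monotone homotopies from $(H_{t+\theta},J_{t+\theta})$ to $(H',J')$, parametrised by $\theta\in S^1$, which define $\Delta$.
\end{enumerate}
In each case the action decreases from input to output, so solutions with non-constant output cannot break at constant orbits. We only consider solutions with non-constant input and output. The group $SH_*^+(W)$ is the direct limit of the $HF^+(H,J)$, and it can already be computed from the Hamiltonians belonging to any single $\alpha$.

A Liouville automorphism $\Phi$ agrees with the lift of $\del\Phi$ on some upper set $U_\Phi$. For $H$ supported in $U_\Phi$ it identifies $CF^+(H,J)$ with $CF^+(\Phi_*H,\Phi_*J)$, and this defines $\Phi_*$. The map $\Phi_*$ is constant along a path $\Phi_\sigma$ of Liouville automorphisms, because continuing all the pairs $\Phi_{\sigma*}(H,J)$ to one much larger pair gives a chain homotopy.

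\begin{definition}
Consider a Floer datum defined on an upper set $U$, with Hamiltonians supported in the interior of $U$. It is \emph{confined} if all solutions contained in $U$ are regular and if, for every filling and every compatible extension of the almost complex structures to $\widehat W$, all solutions of expected dimension at most zero are contained in $U$.
\end{definition}

\noindent The counts given by a confined datum thus depend neither on the filling nor on the extension.

\begin{lemma}\label{lem:confined}
Every admissible Hamiltonian belongs to a confined pair. Any two confined pairs with $H\prec H'$ are joined by confined data of kinds \textup{(b)} and \textup{(c)}, defined on a larger upper set, whose ends extend the given pairs.
\end{lemma}

\begin{proof}
We treat the three kinds together. Choose the datum on an upper set $U_0$ whose interior contains the supports of the Hamiltonians and the upper sets already given. Let $D$ exceed the actions of the orbits of $H$. Choose a contact form $\beta$ such that $\{r_\beta\leq1\}$ misses $U_0$ and all orbits of $\beta$ of period at most $D$ are non-degenerate of positive degree. Extend the almost complex structures over $SY$ so that on $\{r_\beta\leq1\}$ they all equal one $\beta$-cylindrical structure, independent of the domain variables and of $\theta$.

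For a generic choice, all solutions in $SY$ with finitely many negative punctures at such orbits are regular, and the same holds for the translation invariant equations at the two ends. This does not require changing the given pairs on their upper sets. Indeed, solutions contained there are already regular, and all others meet an open set on which $J$ may be perturbed.

We claim that the datum is confined on $\{r_\beta\geq\delta\}$ for small $\delta$. If not, there are $\delta_\nu\to0$, fillings $W_\nu$, extensions $J_\nu$, and solutions $u_\nu$ of expected dimension at most zero which leave $\{r_\beta\geq\delta_\nu\}$. We may assume that they have the same input $x$ and output $y$, and in case (c) that their parameters converge. Their energy is at most $\mathcal A(x)-\mathcal A(y)<D$. By Stokes' theorem the integral of $\beta$ over the preimage of any regular level of $r_\beta$ in $[\delta_\nu,1]$ is also less than $D$.

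Now apply SFT compactness \cite{BEHWZ}, keeping only the top level of the limit. This level is extracted from the parts of the $u_\nu$ lying in $\{r_\beta\geq\delta_\nu\}$, using only the bounds above and the fact that the genus is zero (cf.\ \cite{Fish}). So it does not matter that $W_\nu$ and $J_\nu$ vary. By Stokes' theorem the top level contains no non-constant spheres with only negative punctures. The output cannot be separated from the input by a Reeb orbit or a constant orbit, since the part containing the output would have energy at most $-\mathcal A(y)<0$. Hence the top level is a broken Floer cylinder from $x$ to $y$, with negative punctures at orbits $\gamma_1,\dots,\gamma_l$ of period at most $D$. We have $l\geq1$, because the $u_\nu$ are connected and leave $\{r_\beta\geq\delta_\nu\}$.

A puncture at $\gamma$ lowers the expected dimension by $|\gamma|$, see \cite[\S 9.5]{CO}. So the expected dimensions of the pieces add up to at most $-\sum|\gamma_i|<0$. This contradicts regularity.
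\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
Let $W$ be any filling. Confined data extend to regular Floer data on $\widehat W$. By Lemma \ref{lem:confined}, every element of $SH^+_*(W)$ is represented by a class in $HF^+(H,J)$ for a confined pair. Two such classes represent the same element if and only if they become equal under confined continuation maps, and $\Delta$ is computed by confined data of kind (c). This describes $(SH_*^+(W),\Delta)$ entirely in terms of confined data on $SY$.

A contactomorphism $\psi$ lifts to a diffeomorphism $\tilde\psi$ of $SY$ preserving $\lambda$. It permutes the fillings by changing the identification of their boundaries, so $\tilde\psi$ takes confined data to confined data. Pushing forward by $\tilde\psi$ therefore defines a homomorphism $\rho\colon\Cont(Y,\xi)\to\Aut(SH_*^+(W),\Delta)$.

Let $\Phi$ be a Liouville automorphism with $\del\Phi=\psi$ and let $Z^\sigma$ be the Liouville flow. Then $\Phi_\sigma=Z^{-\sigma}\Phi Z^\sigma$ is a path of Liouville automorphisms, and $\Phi_\sigma=\tilde\psi$ on $Z^{-\sigma}(U_\Phi)$. For large $\sigma$ this set contains the upper set of any given confined pair. On classes coming from that pair we then have $\Phi_*=\Phi_{\sigma*}=\rho(\psi)$. Hence $\Phi_*=\rho(\del\Phi)$.

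Finally, a contact isotopy starting at the identity extends to a path of Liouville automorphisms, by cutting off its homogeneous Hamiltonian. So $\rho$ is trivial on the identity component.
\end{proof}

\section{From Groups to Contact Manifolds}

\subsection{A criterion for infinite generation}

\begin{lemma}\label{lem:criterion}
Let $E$ be a tame abelian group, let $x\in E$ and let $\Lambda\subset\Aut(E)$ be a finitely generated subgroup. Then the torsion elements of the form $gx-x$, $g\in\Lambda$, have bounded order.
\end{lemma}

\begin{proof}
Write $E=T\oplus L$ with $T$ torsion and $L$ free of finite rank, and let $T[m]$ be the subgroup of elements killed by $m$. For a suitable $m$, the group $T[m]\oplus L$ contains $x$ and the images of $L$ under the generators of $\Lambda$ and their inverses. Since $T[m]$ is characteristic, $T[m]\oplus L$ is invariant under $\Lambda$. Its torsion subgroup is $T[m]$.
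\end{proof}

We will apply this to the following groups. For a graded abelian group $A_*$ with an operator $\Delta$ of degree one and square zero, set
\[E(A_*)=\{x\in A_1:\Delta x\text{ is torsion}\}\,/\,\Delta A_0 .\]
This is functorial, and $E(A_*)\otimes\Q$ is the first homology group of $(A_*\otimes\Q,\Delta)$.

\subsection{The group}
We say that a group $G$ has \emph{property $(*)$} if for every $g\neq1$ there is a homomorphism from the centraliser $C_G(g)$ to $\Q$ which is non-zero on $g$. Such a group is torsion free. Recall that $A\subset P$ is \emph{malnormal} if $A\cap pAp^{-1}=1$ for all $p\notin A$.

\begin{lemma}\label{lem:amalgam}
Suppose that $G$ and $P$ have property $(*)$. Then so does any double $G*_AG$, and so does $G*_AP$ if $A$ is malnormal in $P$.
\end{lemma}

\begin{proof}
Consider the action of $g\neq 1$ on the Bass--Serre tree. If $g$ has an axis, then its centraliser acts on the axis by translations, which gives the required homomorphism. Otherwise $g$ fixes a vertex.

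For the double, $g$ then has non-trivial image $\bar g$ under the folding map to $G$, and we pull back a homomorphism from $C_G(\bar g)$. In the malnormal case, $g$ fixes at most one edge at each vertex of type $P$. So its fixed subtree either contains exactly one vertex of type $G$, or is a single vertex of type $P$. The centraliser of $g$ fixes this vertex, and hence is a centraliser in a conjugate of $G$ or $P$.
\end{proof}

\begin{proposition}\label{prop:group}
There is a finitely presented perfect group $\Gamma$ with property $(*)$ and with $H_3(\Gamma)$ tame, which admits automorphisms $\phi_k$ and classes $x,t_k\in H_3(\Gamma)$, $k\geq1$, such that $t_k$ has order $2^k$ and
\[\phi_{k*}x=x+t_k,\qquad\phi_{k*}t_k=t_k.\]
\end{proposition}

\begin{proof}
\textbf{Step 1: a metabelian group.} Let $B=\Z[\frac12]^3$, with standard basis $e_1,e_2,e_3$. Let $S=\{a\in\Z^3:a_1+a_2+a_3=0\}$ act on the $i$-th summand by $2^{a_i}$, and set $G_0=B\rtimes S$. This group is finitely generated. By the theorem of Bieri--Strebel \cite{BS}, it is finitely presented provided that, for every non-zero $v\colon S\to\R$, the module $B$ is finitely generated over the monoid $\{v\geq0\}$ or over the monoid $\{v\leq0\}$. The $i$-th summand is finitely generated over $\{v\geq0\}$ unless $v$ is a positive multiple of $a_i$. As no two of the $a_i$ are proportional on $S$, the condition holds.

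The group $G_0$ has property $(*)$. This is clear for elements with non-zero image in $S$. If $b\in B$ has $b_i\neq0$, then $a_i$ vanishes on the centraliser of $b$, so the $i$-th coordinate of $B$ extends to a homomorphism on this centraliser.

Consider the spectral sequence $H_p(S;\Lambda^qB)\Rightarrow H_{p+q}(G_0)$. For $q=1,2$ the module $\Lambda^qB$ is a sum of three copies of $\Z[\frac12]$, on each of which some element of $S$ acts by $2$. That element acts on the homology of the summand both by $2$ and by the identity, so these two rows vanish. The action on $\Lambda^3B$ is trivial. Hence $H_2(B)\to H_2(G_0)$ is zero and
\[H_3(G_0)=\Lambda^3B=\Z[\tfrac12]\cdot e_1\wedge e_2\wedge e_3 .\]

\noindent\textbf{Step 2: creating torsion.} By Kolpakov--Martelli \cite{KM} there is an orientable hyperbolic $4$-manifold of finite volume with a single cusp, whose cross-section is $T^3$. Let $P$ be its fundamental group. The cusp subgroup is malnormal, and its fundamental class vanishes in $H_3(P)$. Centralisers of non-trivial elements of $P$ are isomorphic to $\Z$ or $\Z^3$, so $P$ has property $(*)$. Form $G_1=G_0*_{\Z^3}P$ by identifying the cusp subgroup with $\langle e_1,e_2,e_3\rangle$. The Mayer--Vietoris sequence shows that $H_3(G_1)$ contains $\Z[\frac12]/\Z$, with finitely generated quotient.

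Next choose finitely many non-trivial elements of $G_1$ which generate $H_1(G_1)$. Along the cyclic group generated by each of them, amalgamate with the fundamental group of a closed hyperbolic integral homology $3$-sphere, using a maximal cyclic (hence malnormal) subgroup of the latter. Each amalgamation adds a summand $\Z$ to $H_3$. The resulting group $G$ is finitely presented and perfect, and has property $(*)$ by Lemma \ref{lem:amalgam}. Moreover $H_3(G)$ is tame, and $e_1\wedge e_2\wedge2^{-k}e_3$ has order $2^k$ in it.

\smallskip
\noindent\textbf{Step 3: the automorphisms.} Let $A=\langle e_1,e_2\rangle\cong\Z^2$ and $\Gamma=G*_AG$. This is finitely presented, perfect and has property $(*)$. Since $H_2(A)\to H_2(G)$ is zero, there is an exact sequence
\[0\to H_3(G)\oplus H_3(G)\to H_3(\Gamma)\to H_2(A)\to0 .\]
So $H_3(\Gamma)$ is tame. The element $m_k=2^{-k}e_3$ of the first factor centralises $A$. Let $\phi_k$ be the identity on the first factor and conjugation by $m_k$ on the second.

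Write $B\Gamma=BG\cup(T^2\times[0,1])\cup BG$. Let $x$ be the class of $T^2\times[0,1]$, capped off by a chain in each copy of $BG$. The automorphism $\phi_k$ is induced by a map which is the identity on both copies of $BG$, and which inserts into the cylinder the loop of tori $T^2\times S^1\to BG$ given by $A\times\langle m_k\rangle$. Hence $t_k=\phi_{k*}x-x$ is the class $\pm e_1\wedge e_2\wedge m_k$ in the first copy of $H_3(G)$. It has order $2^k$ and is fixed by $\phi_k$.
\end{proof}

\subsection{Manifolds and their loop spaces}
We need to realise infinitely many automorphisms on a single manifold. This is possible because the number of stabilisations in the classical comparison of Tietze moves with handle slides, cf.\ \cite{AC}, does not depend on the lengths of the words involved.

\begin{lemma}\label{lem:Q}
Let $\Gamma$ be a finitely presented perfect group and $n\geq4$. There are a closed stably parallelisable $n$-manifold $Q$ with $\pi_1(Q)=\Gamma$ and a symplectic trivialisation $\tau$ of $T(T^*Q)$ such that:
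\begin{enumerate}
\item the map $H_3(Q)\to H_3(\Gamma)$ is zero;
\item every outer automorphism of $\Gamma$ is induced by an orientation preserving diffeomorphism of $Q$ whose cotangent lift preserves $\tau$ up to homotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
Every finite presentation is realised by an oriented spin $(n{+}1)$-dimensional handlebody with handles of index at most $2$. This handlebody is unique up to an orientation preserving diffeomorphism matching the generators. Indeed, after twisting the $1$-handles we can identify the two $1$-handlebodies as spin manifolds. Homotopic attaching links are isotopic since $n\geq4$, and the framings are determined by the spin structure.

Let $\Gamma=\langle X\mid R(X)\rangle$ have $g$ generators and $r$ relators. Add $g+r$ trivial relators and let $N$ be the corresponding handlebody. Given $\phi\in\Aut(\Gamma)$, choose words $w_i$ and $v_i$ representing $\phi(x_i)$ and $\phi^{-1}(x_i)$. Introduce cancelling pairs of handles, giving new generators $Y=\{y_i\}$ and relators $y_i^{-1}w_i(X)$. The words $R(Y)$ and $x_i^{-1}v_i(Y)$ are consequences of $R(X)$ and the $y_i^{-1}w_i(X)$, and conversely. So by handle slides we can first turn the trivial relators into the former $g+r$ words, and then turn the latter $g+r$ relators into trivial ones. After cancelling the generators $X$ we are left with the original presentation in the letters $Y$. By uniqueness we obtain an orientation preserving diffeomorphism of $N$ inducing $\phi$.

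Set $Q=\del N$. Then $\pi_1(Q)=\pi_1(N)=\Gamma$, and (1) holds because $N$ is homotopy equivalent to a $2$-complex. For the same reason the spin manifold $N$ is parallelisable, and $[N,U(n{+}1)]=H^1(N)=0$. So $TN\otimes\C$ has a unique homotopy class of trivialisations, which every diffeomorphism preserves. Its restriction to $Q$ destabilises uniquely to a trivialisation of $TQ\otimes\C=T(T^*Q)|_Q$, and this gives $\tau$.
\end{proof}

The first part of the next proof is in the spirit of Burghelea's computation of the cyclic homology of group rings \cite{Bur}.

\begin{lemma}\label{lem:loop}
Let $\Gamma$ be the group of Proposition \ref{prop:group} and let $Q$ be given by Lemma \ref{lem:Q}. Then $E(H_*(LQ))$ is tame, and there is an injection $H_3(\Gamma)\to E(H_*(LQ))$ which is equivariant for diffeomorphisms of $Q$.
\end{lemma}

\begin{proof}
The group $E(H_*(LQ))$ is the direct sum of groups $E_g$, one for each component $L_gQ$ of $LQ$. Here $g$ runs over the conjugacy classes of $\Gamma$.

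Let $g\neq1$, and let $o=\Delta[pt]\in H_1(L_gQ)$ be the class of an orbit of the rotation. Evaluation at the base point maps $\pi_1(L_gQ)$ to $C_\Gamma(g)$ and sends this orbit to $g$. By $(*)$ there is a class $\theta\in H^1(L_gQ;\Q)$ with $\theta(o)=1$. For $y\in H_1(L_gQ)$ and $\eta\in H^1(L_gQ;\Q)$ we have
\[\langle\theta\cup\eta,\Delta y\rangle=\pm\big(\eta(y)-\theta(y)\eta(o)\big).\]
So if $\Delta y$ is torsion, then $y=\theta(y)\,o$ rationally. Thus $E_g$ is a torsion group.

On the component of contractible loops $\Delta[pt]=0$, so $E_1$ is a subgroup of $H_1(L_1Q)$. We have $\pi_1(L_1Q)=\pi_2(Q)\rtimes\Gamma$ and $\Gamma$ is perfect, so $H_1(L_1Q)$ is the group of coinvariants $\pi_2(Q)_\Gamma$. The spectral sequence of the universal cover gives a natural exact sequence
\[H_3(Q)\xrightarrow{\ 0\ }H_3(\Gamma)\to\pi_2(Q)_\Gamma\to H_2(Q).\]
Hence $H_1(L_1Q)$ is tame, and so is $E(H_*(LQ))$.

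It remains to see that $H_3(\Gamma)\subset E_1$. A class $y\in H_3(\Gamma)$ is represented by a null-homologous map $\sigma\colon S^2\to Q$, which means that $y=(L\sigma)_*z$ for a generator $z$ of $H_1(LS^2)$. The group $H_2(LS^2;\Q)$ is spanned by the sphere of constant loops. So $\Delta y=(L\sigma)_*\Delta z$ is rationally a multiple of $\sigma_*[S^2]=0$.
\end{proof}

\subsection{Extending diffeomorphisms over flexible handles}

\begin{proposition}\label{prop:W}
Let $(M,\xi_0)$ be as in Theorem \ref{thm:main}. Let $Q$ be a closed connected oriented $n$-manifold with $H_1(Q)=0$, and let $\tau$ be a symplectic trivialisation of $T(T^*Q)$. Then there is a simply connected domain $W$, flexible relative to $Q$ and with $c_1(W)=0$, such that:
\begin{enumerate}
\item $\del W=(M,\xi)$, where $\xi$ is homotopic to $\xi_0$ as an almost contact structure;
\item the restriction $H^i(W)\to H^i(Q)$ is zero for $0<i<n$;
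\item if $f$ is an orientation preserving diffeomorphism of $Q$ and $T^*f$ preserves $\tau$ up to homotopy, then after an isotopy of $f$ there is a Liouville automorphism $\Phi$ equal to $T^*f$ near $Q$. Moreover $\del\Phi$ is smoothly isotopic to a diffeomorphism supported in a disc.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: a filling of the sphere.} Let $V\simeq Q\vee S^n$ be the plumbing of $D^*Q$ with $S^n\times D^n$ over a disc $D_0\subset Q$. It is obtained from $D^*Q$ by attaching one $n$-handle. As $TV$ is trivial over $S^n$, we can extend $\tau$ to a real trivialisation of $TV$.

By framed surgery below the middle dimension, attach handles of index at most $n-2$ to $V$ so that the result $V'$ is $(n{-}3)$-connected and $\tau$ extends. The group $H_{n-2}(V)=H^2(Q)$ is free because $H_1(Q)=0$, and $H_{n-2}(V',V)$ is free for dimension reasons. So $H_{n-2}(V')$ is free. Kill a basis of it by framed $(n{-}1)$-handles, and call the result $W_0$. Since $H_{n-1}(V)=H^1(Q)=0$, the manifold $W_0$ is $(n{-}1)$-connected, and $H_n(V)\to H_n(W_0)$ is an isomorphism.

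The sphere $S^n$ has trivial normal bundle and meets $Q$ once. Surgery on it therefore turns $W_0$ into a contractible manifold with the same simply connected boundary. Hence $\del W_0\cong S^{2n-1}$. Let $\eta$ be the non-degenerate $2$-form on $W_0$ which is standard with respect to $\tau$. It extends the symplectic form of $D^*Q$, and by Theorem \ref{thm:CE} it makes $W_0$ flexible relative to $Q$.

\smallskip
\noindent\textbf{Step 2: adjusting the boundary.} Homotopy classes of almost contact structures on $S^{2n-1}$ form a group under connected sum. Let $\zeta$ be the class of $\del W_0$. Since $\pi_{2n-1}(SO/U)$ has order at most two, $\xi_0\,\#\,(-2\zeta)$ has the same stable complex structure as $\xi_0$. By \cite[Theorem 1.2]{BCS}, whether an almost contact manifold has a Stein filling depends only on its stable complex structure. So $(M,\xi_0\,\#\,(-2\zeta))$ has a Stein filling $X$. As $n\geq4$, the inclusion $M\subset X$ is an isomorphism on $\pi_1$ and $H^2$. Thus $X$ is simply connected and $c_1(X)=0$.

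Let $X'$ be a flexible Weinstein domain in the almost complex class of $W_0\,\natural\,X$, and set $W=W_0\,\natural\,X'$. Then (1) holds, and (2) holds because the restriction factors through $H^i(W_0)=0$.

\smallskip
\noindent\textbf{Step 3: extending $f$.} Isotope $f$ to be the identity near $D_0$. Rescale $T^*f$ radially so that it preserves $D^*Q$, without changing it near $Q$ or over $D_0$. It then extends by the identity to a diffeomorphism $F_0$ of $V$.

Using $\tau$, regard $dF_0$ as a map $h\colon V\to GL_{2n}(\R)$. Near $Q$ it takes values in $Sp_{2n}(\R)$ and is null-homotopic in that group, by assumption. On $S^n$ it is the identity matrix. Hence $h$ is homotopic, relative to a neighbourhood of $Q$, to a null-homotopic map $V\to Sp_{2n}(\R)$. It follows that $h$ extends to a map $\hat h\colon W_0\to GL_{2n}(\R)$ which can be deformed into $Sp_{2n}(\R)$ relative to a neighbourhood of $Q$.

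The cobordism $C=W_0\setminus\mathrm{Int}(V)$ is built on $\del V$ with handles of index at most $n-1$. It is $(n{-}2)$-connected, because $W_0$ is obtained from it by attaching handles of index at least $n$. So $F_0|_{\del V}$ extends to a continuous map $C\to C$, which we cover by the bundle isomorphism given by $\hat h$. By the Smale--Hirsch theorem this bundle map is homotopic, relative to $\del V$, to the derivative of an immersion. The cores of the handles have dimension less than $n$, so after a small perturbation the immersion embeds a neighbourhood of $\del V$ and the cores.

Shrinking $C$ into this neighbourhood, we obtain an embedding $F\colon W_0\to\mathrm{Int}(W_0)$ extending $F_0$, with $dF$ homotopic to $\hat h$ relative to $V$. It is an isomorphism on $H_n(W_0)=H_n(V)$, and hence a homotopy equivalence. The complement of its image is thus a simply connected $h$-cobordism. So $F$ is isotopic relative to $V$ to a diffeomorphism of $W_0$, which we also call $F$. By the choice of $\hat h$, the form $F^*\eta$ is homotopic to $\eta$ relative to a neighbourhood of $Q$.

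We may assume that $F$ is the identity near the point where the boundary connected sum is formed. Since $SO(2n)/U(n)$ is simply connected, we may also assume that the homotopy of forms is constant there. Extend $F$ by the identity over $X'$ and apply Corollary \ref{cor:hprinciple}. This proves (3), as $F|_{\del W}$ is supported in the complement of a ball in the sphere $\del W_0$.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Gamma$, $\phi_k$, $x$ and $t_k$ from Proposition \ref{prop:group}, $Q$ from Lemma \ref{lem:Q}, and $W$ with boundary $(M,\xi)$ from Proposition \ref{prop:W}. Realise $\phi_k$ by a diffeomorphism of $Q$. Let $\Phi_k$ be the resulting Liouville automorphism and set $\psi_k=\del\Phi_k$. We prove the following stronger statement:
\begin{equation}\label{eq:claim}
\text{for any $N\geq1$, no finitely generated subgroup of $\pi_0\Cont(M,\xi)$ contains all the $\psi_k^N$.}
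\end{equation}

By Theorems \ref{thm:ADC} and \ref{thm:action}, the group $\pi_0\Cont(M,\xi)$ acts on $E(SH^+_*(W))$, and $\psi_k$ acts as $\Phi_{k*}$. Consider the maps
\[E(H_*(LQ))\xleftarrow{\ \pi\ }E(SH_*(W))\xrightarrow{\ j\ }E(SH^+_*(W)).\]
By Theorem \ref{thm:SH}(1) the first is a rational isomorphism. It is therefore injective modulo torsion, so $E(SH_*(W))$ is tame by Lemma \ref{lem:loop}.

We next examine $j$, using \eqref{eq:les}. The map $j_0$ is onto, since $H^{n+1}(W)=0$. For $k=1,2$ the map $H^{n-k}(W)\to SH_k(W)$ is rationally zero, by Theorem \ref{thm:SH} and Proposition \ref{prop:W}(2). So $j_1$ and $j_2$ have finite kernels. As $j_0$ is onto, the kernel of $j$ on $E(SH_*(W))$ is a quotient of $\ker j_1$, and so is finite. As $\ker j_2$ is finite, $\Delta j_1y$ is torsion only if $\Delta y$ is. Hence the cokernel of $j$ embeds in the cokernel of $j_1$, which is a subgroup of $H^n(W)$. It follows that $E(SH_*^+(W))$ is tame.

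Regard $x$ and $t_k$ as elements of $E(H_*(LQ))$ by Lemma \ref{lem:loop}. Choose $c\geq1$ and $\tilde x\in E(SH_*(W))$ with $\pi\tilde x=cx$. By Theorem \ref{thm:SH}(3),
\[\pi\big(\Phi_{k*}^N\tilde x-\tilde x\big)=cN\,t_k .\]
Since $\pi$ is rationally injective, $\Phi^N_{k*}\tilde x-\tilde x$ is torsion, and its order is at least $2^k/cN$. Since $j$ has finite kernel, the elements
\[\rho(\psi_k^N)\,j\tilde x-j\tilde x\in E(SH^+_*(W))\]
are torsion of unbounded order. Now \eqref{eq:claim} follows from Lemma \ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
By Baumslag--Dyer--Miller \cite{BDM} there is a finitely presented acyclic group containing every finitely presented group. Let $G$ be the free product of two copies of it, so that in addition $G$ has trivial centre. It suffices to embed $G$. As $n\geq5$, Kervaire's theorem \cite{Ker} provides a stably parallelisable homology $n$-sphere $\Sigma$ with $\pi_1(\Sigma)=G$.

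Let $O\subset\Sigma$ be an open regular neighbourhood of a $2$-skeleton and let $K=\Sigma\setminus O$. Both $O$ and $K$ have fundamental group $G$, the latter because the skeleton has codimension at least $3$. Form $Q=\Sigma\,\#\,\Sigma$ along a disc $D$ in the interior of $K$. Let $O_1,O_2\subset Q$ be the two copies of $O$.

We apply Proposition \ref{prop:W} to $Q$, taking care to attach all handles over $O_1\cup O_2$. Choose $D_0\subset O_1$. Over each $O_i$ attach $2$-handles along generators of $\pi_1(O_i)$. This kills the fundamental group, and creates one free generator of $H_2$ for each handle. Since $H_1(O_i)=0$, these generators are carried by the unions of the $O_i$ with the cores of their handles. These unions are simply connected, so we can kill the generators by $3$-handles attached over them. As $Q$ is a homology sphere, this already gives $W_0$. The attaching spheres are made isotropic, and in the critical case loose, by $C^0$-small isotopies \cite[Chapter 7]{CE}. Finally, we form the sum with $X'$ at a point over $O_1$. Write $(M,\xi')=\del W$.

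With these choices $\widehat W$ contains the cotangent bundle of $K'=Q\setminus(O_1\cup O_2)$, with its canonical Liouville form. If $f$ is supported in the interior of $K'$, then $T^*f$ extends by the identity to a Liouville automorphism. Its boundary value is supported in a fixed disc $D_M\subset M$, coming from the summand $\del W_0$. This construction respects composition and isotopy.

The spin structure splits the fundamental group of the oriented frame bundle of $K$ as $G\times\Z/2$. So pushing the disc $D$ around loops in the first copy of $K$ gives homomorphisms
\[G\to\pi_0\Diff_\del(K\setminus\mathrm{Int}(D))\to\pi_0\Cont(M,\xi').\]
With a suitable convention for the direction of pushing, $u\in G$ acts on $\pi_1(Q)=G*G$ by the identity on the first factor, and on the second factor by conjugation with the element $u$ of the first.

By \eqref{eq:les} and Theorem \ref{thm:SH}, the space $SH_0^+(W;\Q)$ maps equivariantly onto $H_0(LQ,Q;\Q)$, which has the non-trivial conjugacy classes of $G*G$ as a basis. Let $u\neq1$. Choose $a$ in the first factor not commuting with $u$, and $b\neq1$ in the second. Then $u$ sends the conjugacy class of $ab$ to that of $(u^{-1}au)b$. These classes differ, since both words are cyclically reduced and neither is a cyclic permutation of the other. By Theorems \ref{thm:ADC} and \ref{thm:action}, the image of $u$ in $\pi_0\Cont(M,\xi')$ is non-trivial.

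Finally, let $\mathcal F$ be the group of components of the formal contactomorphisms supported in $D_M$. Forgetting the formal data gives an exact sequence
\[\pi_{2n}\big(SO(2n{-}1)/U(n{-}1)\big)\to\mathcal F\to\pi_0\Diff_\del(D_M)\]
whose outer terms are abelian. So $\mathcal F$ is solvable, and the perfect group $G$ maps trivially to it.
\end{proof}

\section{Loops of Stein fillable contact structures}

Let $\Xi(M)$ denote the space of contact structures on $M$. Bowden--Crowley \cite[\S 4]{BC} found loops of infinite order in $\Xi(S^{2n-1})$, based at flexibly fillable structures. Our examples show that a component of this space need not have finite type.

\begin{theorem}\label{thm:loops}
For the contact structure $\xi$ constructed in the proof of Theorem \ref{thm:main}, neither $\pi_1(\Xi(M),\xi)$ nor the group of smoothly trivial contact mapping classes is finitely generated.
\end{theorem}

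\begin{proof}
Gray stability gives an exact sequence
\[\pi_1(\Xi(M),\xi)\to\pi_0\Cont(M,\xi)\to\pi_0\Diff(M),\]
so it suffices to treat the kernel of the second map. By Proposition \ref{prop:W}(3), each $\psi_k$ is smoothly isotopic to a diffeomorphism supported in a disc. The group $\pi_0\Diff_\del(D^{2n-1})$ is the finite group of homotopy $2n$-spheres. If $N$ is its order, then the kernel contains all the $\psi_k^N$. By \eqref{eq:claim} it is not finitely generated.
\end{proof}

\begin{remark}
Our methods do not answer Question \ref{q:main} in dimension $5$. There closed geodesics of index zero give Reeb orbits of degree zero, so the proof of Theorem \ref{thm:ADC} breaks down, and Lemma \ref{lem:Q} has no counterpart for $3$-manifolds. They also say nothing about the standard contact structure on the sphere.
\end{remark}

\end{document}
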